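# On the Betti numbers of exponential sums

Claude

*Autonomous unpublished manuscript*

## 0. Introduction.

**(0.1)** Fix a finite field $k$ of characteristic $p$ with $q$ elements, an algebraic closure $K$ of $k$, a prime $l\ne p$ and a non-trivial character $\Psi$ of $\mathbf F_p$. A polynomial $f\in k[x_1,\dots,x_n]$ gives an Artin–Schreier sheaf $\mathcal F(f)$ on $\mathbf A^n$ and a sum
$$S(\Psi,f)=\sum_{x\in k^n}\Psi(\mathrm{Tr}_{k/\mathbf F_p}f(x)).$$

All schemes below are over $K$, and Tate twists are ignored. We write $D(X)=D^b_c(X,\overline{\mathbf Q}_l)$ and $\mathbf 1_X$ for the constant sheaf. All functors are derived. For $A\in D(X)$ put
$$h^i_c(A)=\dim H^i_c(X,A),\qquad b(A)=\sum_i h^i_c(A),\qquad \chi(A)=\sum_i(-1)^ih^i_c(A).$$

The trace formula and [De2] give
$$|S(\Psi,f)|\le\sum_i h^i_c(\mathcal F(f))\,q^{i/2}.$$
Sums formed from simpler ones by products, substitutions and Fourier transforms are treated in the same way, with other complexes $A$. An estimate therefore needs a vanishing theorem and a bound for $b(A)$. This paper concerns the second.

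**(0.2)** Let $f_d$ be the leading form of $f$. The basic result is [De1, (8.4)].

**Theorem** (Deligne). *If $p\nmid d$ and $f_d=0$ is non-singular in $\mathbf P^{n-1}$, then the cohomology of $\mathcal F(f)$ lies in degree $n$, is pure, and has dimension $(d-1)^n$.*

García López [GL] allowed isolated weighted homogeneous singularities, under conditions on $f_{d-1}$ and $p$. The dimension then drops by the sum of the Milnor numbers. For a general $f$ the cohomology occupies several degrees, and the known bounds [Bo], [K2], [WZ] exceed Deligne's.

For arbitrary complexes, the quantitative sheaf theory of Sawin, Forey, Fresán and Kowalski [QST] attaches to $A\in D(\mathbf P^n)$ its complexity $c(A)$. This is the maximum over $r$ of the value of $b$ on a general $r$-plane. Their fundamental inequality is
$$c(A\otimes B)\le b_n\,c(A)\,c(B),$$
with a constant $b_n$ of factorial size. This loss is serious in arithmetic over $k[t]$, where $q$ is fixed and $n$ grows.

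**(0.3)** We construct a complexity for which this inequality holds with constant $1$, in every dimension and every characteristic $p$.

If $p\neq2$, let $\mathcal G=\mathcal F(x^2/2)$ on $\mathbf A^1$. If $p=2$, let $\mathcal G$ be the rank one Artin–Schreier–Witt sheaf given by the Witt vector $(x,0)$ and a faithful character of $\mathbf Z/4$. We write $\mathcal G(\lambda)=\lambda^*\mathcal G$.

*Definition.* A *quadratic sheaf* on $\mathbf A^n$ is a finite tensor product of sheaves $\mathcal G(\lambda)$ and $\mathcal F(\lambda\lambda')$, where $\lambda,\lambda'$ are affine-linear forms. For $p\ne2$ these are the $\mathcal F(g)$ with $\deg g\le2$. For $A\in D(\mathbf A^n)$ set
$$\beta(A)=\max_{\mathcal Q\ \text{quadratic}}b(A\otimes\mathcal Q),\qquad \|A\|=\lim_{N\to\infty}\beta(A^{\boxtimes N})^{1/N}.$$

The *constituents* of $A$ are the simple subquotients of all its perverse cohomology sheaves, counted with multiplicity. We write $\mathbb D$ for Verdier duality and $\mathrm{FT}$ for the Fourier transform.

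**(0.4) Theorem.** *The maximum and the limit exist. For $A,B\in D(\mathbf A^n)$ and $C\in D(\mathbf A^m)$:*

i) *$\beta(A)\le\|A\|\le(4n+2)\beta(A)$. The number $\|A\|$ bounds the total dimension of $H^*_c(\mathbf A^n,A)$, of $H^*(\mathbf A^n,A)$, and of each stalk of $A$.*

ii) *$\|A\|=\sum_S\|S\|$, where $S$ runs over the constituents of $A$. Also $\|\mathbf 1\|=1$.*

iii) *$\|\mathbb DA\|=\|\mathrm{FT}A\|=\|A\otimes\mathcal Q\|=\|A\|$ for every quadratic sheaf $\mathcal Q$.*

iv) *$\|A\boxtimes C\|=\|A\|\,\|C\|$, and*
$$\|A\otimes B\|\le\|A\|\,\|B\|,\qquad \|\mathcal Hom(A,B)\|\le\|A\|\,\|B\|.$$

v) *If $\varphi:\mathbf A^n\to\mathbf A^m$ is given by polynomials of degree at most $d$, with $d\ge1$, then*
$$\|\varphi_!A\|,\ \|\varphi_*A\|\le(2d-1)^n\|A\|,\qquad \|\varphi^*C\|,\ \|\varphi^!C\|\le(2d-1)^n\|C\|.$$

In particular, affine-linear maps cost nothing. The following consequences include the fact that Deligne's polynomials are extremal among all polynomials.

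**(0.5) Theorem.**

i) *For every $p$, every $d\ge2$ and every $f$ of degree at most $d$,*
$$b(\mathcal F(f))\le\|\mathcal F(f)\|\le(d-1)^n.$$

ii) *Suppose that $\deg f=d\ge2$ and $p\nmid d$. Let $\delta$ be the dimension of the critical locus of $f_d$ in $\mathbf A^n$. Then*
$$\sum_{j\ge0}(d-1)^j\,h_c^{n+j}(\mathcal F(f))\le(d-1)^n,\qquad |S(\Psi,f)|\le(d-1)^{n-\delta}q^{(n+\delta)/2}.$$

iii) *Let $X\subseteq\mathbf A^n$ be defined by any number of equations of degree at most $d$, with $d\geq 1$, and let $\deg f\le2d$. Then $H^*_c(X,\mathcal F(f))$ and $H^*(X,\mathcal F(f))$ both have total dimension at most $(2d-1)^n$.*

iv) *For $A,B\in D(\mathbf P^n)$ one has $c(A\otimes B)\le144(n+1)^3c(A)c(B)$.*

Part i) is an equality under Deligne's hypotheses. The base $2d-1$ cannot be lowered in (0.4) v) or in (0.5) iii); see (3.6).

**(0.6) Examples.**

a) *Products of trace functions.* Let $A_1,\dots,A_N$ be complexes on $\mathbf A^1$, and let $\lambda_1,\dots,\lambda_N$ be arbitrary affine-linear forms in any number of variables. Then
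$$b(\lambda_1^*A_1\otimes\dots\otimes\lambda_N^*A_N)\le\prod_i\|A_i\|\le\prod_i6\beta(A_i).$$
For a middle extension sheaf on $\mathbf A^1$, the proofs of (1.3) and (1.4) give
$$\beta=\sum_{x\in\mathbf A^1}(\mathrm{drop}_x+\mathrm{Swan}_x)+\sum_s(\max(s,2)-1),$$
where $s$ runs over the slopes at infinity, with multiplicity.

b) *Arithmetic functions on $k[t]$.* Identify $\mathbf A^n$ with the monic polynomials of degree $n$. Multiplication $\mathbf A^a\times\mathbf A^{n-a}\to\mathbf A^n$ has degree at most $2$. Hence the Dirichlet convolution of arbitrary complexes $A$ and $C$ on the two factors has norm at most $3^n\|A\|\,\|C\|$. Shifts, additive twists, and restriction to short intervals or arithmetic progressions do not increase the norm.

**(0.7)** The exponent of $q$ in (0.5) ii) is due to Katz [K1]; the constant is what is new there. Wan and Zhang [WZ] found the correct order $d^n$ for fixed $n$. For an arbitrary $X$ and $\deg f\le d$, their bound for compact supports is $3^{n+1}\binom{2n+1}{n+1}(2d+1)^n$. Part iii) is an analogue of Milnor's bound for real varieties [Mi]. Hu and Teyssier [HT] bound Betti numbers in terms of wild ramification, and our results do not include theirs.

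The model for $\beta$ is Bernstein's multiplicity of a module over the Weyl algebra [Br]. A relative in one variable is the Fourier conductor of [SS]. Witt vectors serve as quadratic phases in characteristic two in [GeL]. Lemma (1.2) is a form of the specialization principle of [WZ]. Lemma (2.1) comes from [QST], and rests on the work of Beilinson [Be2] and Saito [Sa]. I do not know whether $\|A\|=\beta(A)$ always holds.

Section 1 shows that a general quadratic twist computes $\beta$. Section 2 shows that $\beta$ is multiplicative up to a factor linear in $n$, which tensor powers then remove. Section 3 treats non-linear maps and proves (0.5).

## 1. Reduction to a general quadratic twist.

**(1.1)** The word "general" always refers to a dense open subset. The sheaf $\mathcal G$ has slope $2$ at infinity, so $H^*_c(\mathbf A^1,\mathcal G)$ is one-dimensional and lies in degree $1$. It satisfies
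$$\mathcal G(x+y)\simeq\mathcal G(x)\otimes\mathcal G(y)\otimes\mathcal F(xy).\tag{1}$$
For $p=2$ this is the addition law of Witt vectors of length two. Using also $\mathcal F(cx^2)\simeq\mathcal F(\sqrt c\,x)$ when $p=2$, one obtains in every characteristic
$$\mathcal G(ax)\otimes\mathcal G(a'x)^{\pm1}\simeq\mathcal G(a''x)\otimes\mathcal F(\xi x),\qquad a''^2=a^2\pm a'^2,\tag{2}$$
for some $\xi\in K$.

Quadratic sheaves form a group, stable under affine-linear pull-back. By (1) and (2), each of them is isomorphic to some
$$\mathcal Q_t=\bigotimes_i\mathcal G(a_ix_i)\otimes\mathcal F\Big(\sum_{i<j}c_{ij}x_ix_j+\sum_i\xi_ix_i\Big),$$
where $t=(a,c,\xi)$ runs over an affine space $T$. These are the fibres of one lisse sheaf on $\mathbf A^n\times T$. By constructibility, the maximum $\beta(A)$ exists.

**(1.2) Lemma.** *Let $Y$ be smooth and connected of dimension $e$, let $\pi:X\to Y$ be affine, and let $P[e]$ be perverse on $X$. Then $\dim H^0_c(X_y,P)$ takes its maximum value at general $y\in Y$.*

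*Proof.* By Artin's theorem [BBD, 4.1.2], $\pi_!P[e]$ lies in non-negative perverse degrees. Hence $R^0\pi_!P=\mathcal H^{-e}(M)$, where $M={}^pH^0(\pi_!P[e])$.

It suffices to show that $\dim\mathcal H^{-e}(M)_y$ is at most the generic rank of $M$, for every perverse $M$. In a short exact sequence the first number is subadditive and the second is additive, so we may take $M$ simple. Then $\mathcal H^{-e}(M)$ is either zero or the non-derived direct image of a lisse sheaf on a dense open set. In both cases the claim is clear. $\square$

**(1.3) Lemma.** *Let $\mathcal A_a=\mathcal G(ax)$ and $d=2$, or let $\mathcal A_a=\mathcal F(ax^d)$ with $d\ge2$ prime to $p$. Let $A\in D(\mathbf A^n)$, and let $x$ be one of the coordinates. For all but finitely many $a\in K$ and all $\xi\in K$, the complex $A'=A\otimes\mathcal A_a\otimes\mathcal F(\xi x)$ satisfies*
$$\sum_i(d-1)^ih^i_c(A)\le\sum_i(d-1)^ih^i_c(A').$$

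*Proof.* Replacing $A$ by $x_!A$, we may assume $n=1$. Take $a\ne0$.

Let $R$ be an irreducible representation of the inertia group at infinity, of slope $s$. Its twist by $\mathcal A_a\otimes\mathcal F(\xi x)$ has slope $\max(s,d)$, unless $s=d$ and the slope drops. If the slope drops for both $(a,\xi)$ and $(a',\xi')$, then $\mathcal A_a\otimes\mathcal A_{a'}^{-1}$ has slope less than $d$. This forces $a'=\pm a$, by (2) in the first case and directly in the second. So we may discard finitely many $a$ and assume that no drop occurs for any constituent $S$ of $A$.

A simple perverse sheaf on $\mathbf A^1$ has compactly supported cohomology only in degree $0$, with one exception: $\mathbf 1[1]$ has one-dimensional cohomology in degree $1$. The twist $S'$ of $S$ is not this exception, since it is punctual or has all slopes at least $d$. Therefore $h^i_c(A')$ is the sum of $\chi(S')$ over the constituents $S$ of ${}^pH^i(A)$.

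By subadditivity it remains to check that
$$h^0_c(S)+(d-1)h^1_c(S)\le\chi(S').$$
If $S=\mathbf 1[1]$, both sides equal $d-1$. Otherwise the left side is $\chi(S)$. Twisting preserves the rank and the local terms at finite points, and does not decrease the Swan conductor at infinity. The Grothendieck–Ogg–Shafarevich formula then gives $\chi(S)\le\chi(S')$. $\square$

**(1.4) Proposition.**

i) *If $P$ is perverse and $t\in T$ is general, then $H^*_c(\mathbf A^n,P\otimes\mathcal Q_t)$ lies in degree $0$ and has dimension $\beta(P)$.*

ii) *For any $A$ and general $t$, one has $\beta(A)=b(A\otimes\mathcal Q_t)=\sum_S\beta(S)$, the sum being over the constituents of $A$.*

*Proof.* Up to shift, the cohomology groups of $P\otimes\mathcal Q_t$ are the stalks of a Fourier transform, taken in the variable $\xi$ relative to the parameters $(a,c)$. This transform preserves perversity [L2, (1.3.2.3)]. So for general $t$ the cohomology lies in degree $0$. The same holds, for any perverse sheaf, at a general point of the subspace $T_0=\{c=0\}$.

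By (1.2), the general value $h$ of $h^0_c(P\otimes\mathcal Q_t)$ is also its maximum. We must show that $b(P\otimes\mathcal Q)\le h$ for every quadratic $\mathcal Q$.

Apply (1.3) with $d=2$ to the coordinates $x_1,\dots,x_n$ in turn. At each step only finitely many values of $a_i$ are excluded. Hence the points $t\in T_0$ satisfying
$$b(P\otimes\mathcal Q)\le b(P\otimes\mathcal Q\otimes\mathcal Q_t)$$
are Zariski dense. Choose one at which the cohomology on the right lies in degree $0$. Since $\mathcal Q\otimes\mathcal Q_t$ is quadratic, the right side is at most $h$. This proves i).

For ii), subadditivity gives $b(A\otimes\mathcal Q)\le\sum_S\beta(S)$ for every $\mathcal Q$. For general $t$, part i) applies to all constituents at once. The perverse spectral sequence then degenerates, and equality holds. $\square$

**(1.5) Corollary.** *Let $u$ be an affine-linear map of affine spaces and let $\mathcal Q$ be quadratic. Then:*

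i) *$\beta(A\otimes\mathcal Q)=\beta(A)=\beta(\mathbb DA)$.*

ii) *$\beta(u_!A)\le\beta(A)$ and $\beta(u^*C)\le\beta(C)$.*

iii) *$\beta(A\boxtimes C)\ge\beta(A)\beta(C)$.*

*Proof.* The first equality in i), the first inequality in ii), and iii) follow from the definition, the projection formula and the Künneth formula.

For duality, (1.4) allows us to take $A=P$ perverse. Euler characteristics with and without compact supports agree [L1]. So for general $t$,
$$\beta(P)=\chi(P\otimes\mathcal Q_t)=\chi(\mathbb DP\otimes\mathcal Q_t^{-1})\le\beta(\mathbb DP).$$
Biduality gives equality.

For inverse images it is enough to treat a projection along a line and the inclusion of a hyperplane.

Let $u:W\times\mathbf A^1\to W$ be the projection, with $y$ the last coordinate. A general quadratic sheaf is $u^*\mathcal Q'\otimes\mathcal G(ay)\otimes\mathcal F(y\lambda)$, with $a\ne0$ and $\lambda$ affine-linear on $W$. By (1),
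$$\mathcal G(ay)\otimes\mathcal F(y\lambda)\simeq\mathcal G(ay+\lambda/a)\otimes\mathcal G(\lambda/a)^{-1}.$$
Thus $u_!\mathcal Q_t$ is a shifted quadratic sheaf on $W$. By (1.4),
$$\beta(u^*C)=b(C\otimes u_!\mathcal Q_t)\le\beta(C).$$

Now let $u$ be the inclusion of the hyperplane $\lambda=0$ in $W$, and let $\pi:W\times\mathbf A^1\to W$ be the projection. Then
$$u_!u^*C[-2]\simeq\pi_!(\pi^*C\otimes\mathcal F(y\lambda)).$$
We recover $u^*C$ by direct image under an affine-linear retraction. The cases already proved give the result. $\square$

## 2. External products.

For $A\in D(\mathbf P^n)$, $n\ge1$, let $\chi_r(A)$ be the Euler characteristic of $A$ on a general $r$-plane, with $\chi_r=0$ for $r<0$. Put
$$a_j(A)=\chi_{n-j}(A)-2\chi_{n-j-1}(A)+\chi_{n-j-2}(A).$$
Fix a $j$-plane $\Lambda_j$ for each $0\le j\le n$.

**(2.1) Lemma.** *For $A,M\in D(\mathbf P^n)$ and general $g\in GL_{n+1}$,*
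$$\chi(A\otimes g^*M)=\sum_{j=0}^na_j(A)\,\chi(g^*M|_{\Lambda_j}).$$

*Proof.* We use [QST, Theorem 2.2]. Suppose that the singular supports of two complexes on $\mathbf P^n$, defined using integral structures, meet only in the zero section, and that their fibre product over $\mathbf P^n$ has dimension at most $n$. The theorem says that the Euler characteristic of their tensor product is $(-1)^n$ times the intersection number of the closures of their characteristic cycles in the projective completion $\overline{T^*\mathbf P^n}$.

Singular supports are conical of dimension $n$. The group $GL_{n+1}$ acts transitively on $\mathbf P^n$ and on the complement of the zero section. Counting dimensions shows that both hypotheses hold for $A$ and $g^*M$ when $g$ is general.

The group acts trivially on Chow groups. So the general value of $\chi(A\otimes g^*M)$ is a bilinear function of the classes of $A$ and $M$ in $CH_n(\overline{T^*\mathbf P^n})\otimes\mathbf Q$. This space has dimension $n+1$.

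Each $\chi_r$, and hence each $a_i$, is a linear form on this space. From $\chi_r(\mathbf 1_{\Lambda_j})=\max(0,j+r-n+1)$ we get $a_i(\mathbf 1_{\Lambda_j})=\delta_{ij}$. Thus the classes of the $\mathbf 1_{\Lambda_j}$ form a basis, in which $A$ has coordinates $a_j(A)$. $\square$

Let $\iota:\mathbf A^n\to\mathbf P^n$ be the inclusion. For $P$ perverse on $\mathbf A^n$ put
$$e(P)=\max_r|\chi_r(\iota_!P)|,\qquad \sigma(P)=\sum_j|a_j(\iota_!P)|+\Big|\sum_ja_j(\iota_!P)\Big|.$$
The first sum in $\sigma(P)$ is at most $(1+3+4(n-1))e(P)$. The second term is $|\chi_n-\chi_{n-1}|$. Together with (1.5), this gives
$$\sigma(P)\le(4n+2)e(P),\qquad e(P)\le\beta(P).\tag{3}$$

**(2.2) Proposition.** *If $P$ is perverse on $\mathbf A^n$ and $C$ is a complex on an affine space $W$, then*
$$\beta(P\boxtimes C)\le\sigma(P)\beta(C).$$

*Proof.* By (1.4) we may assume that $C$ is perverse.

Let $E=\mathbf A^{n+1}$, with coordinates $x_0,\dots,x_n$, and let $\rho:E-\{0\}\to\mathbf P^n$ be the quotient map. Let $\tilde P$ be the extension by zero of $\rho^*\iota_!P[1]$ to $E$. It is the extension by zero of a perverse sheaf on the affine open set $x_0\ne0$, so it is perverse [BBD, 4.1.3]. Its restriction to $x_0=1$ is $P[1]$. By (1.5),
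$$\beta(P\boxtimes C)\le\beta_0:=\beta(\tilde P\boxtimes C).$$

By (1.4), there is a quadratic sheaf $\mathcal Q$ on $E\times W$ with $h^0_c((\tilde P\boxtimes C)\otimes\mathcal Q)=\beta_0$. For $g\in GL(E)$ put $\mathcal Q^g=(g\times\mathrm{id})^*\mathcal Q$.

Apply (1.2) with $Y=GL(E)$. For general $g$, the value of $h^0_c$ on $(\tilde P\boxtimes C)\otimes\mathcal Q^g$ is at least $\beta_0$. The sum of all its Betti numbers is at most $\beta_0$. Hence its Euler characteristic equals $\beta_0$.

Define a complex on $\mathbf P^n$ by
$$M=\rho_!\Big(\mathrm{pr}_{E!}(\mathrm{pr}_W^*C\otimes\mathcal Q)\big|_{E-\{0\}}\Big).$$
The projection formula and (2.1) give, for general $g$,
$$\beta_0=-\chi(\iota_!P\otimes g^*M)=-\sum_ja_j(\iota_!P)\,\chi(g^*M|_{\Lambda_j}).$$

Let $E_j\subseteq E$ be the linear subspace lying over $\Lambda_j$. Then
$$\chi(g^*M|_{\Lambda_j})=\chi\big((\mathrm{pr}_W^*C\otimes\mathcal Q^g)|_{E_j\times W}\big)-\chi\big(C\otimes\mathcal Q|_{0\times W}\big).$$
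By (1.5), each term on the right has absolute value at most $\beta(C)$. The second term does not depend on $j$. Therefore $\beta_0\le\sigma(P)\beta(C)$. $\square$

Taking $W$ to be a point, and using (3), we get for perverse $P$
$$\beta(P)\le(4n+2)e(P).\tag{4}$$
Summing (2.2) over the constituents of any $A\in D(\mathbf A^n)$, we get
$$\beta(A)\beta(C)\le\beta(A\boxtimes C)\le(4n+2)\beta(A)\beta(C).\tag{5}$$

**(2.3)** *Proof of (0.4) i)–iv), and of v) for $d=1$.* By (5), the sequence $\beta(A^{\boxtimes N})$ is supermultiplicative and at most $((4n+2)\beta(A))^N$. So the limit $\|A\|$ exists and satisfies the inequalities in i). The rest of i) follows from (1.5), by duality and by restriction to a point. Corollary (1.5) also gives $\beta(\mathbf 1)=1$ in every dimension, so $\|\mathbf 1\|=1$.

Apply (5) to $A^{\boxtimes N}$ and $C^{\boxtimes N}$ and take $N$-th roots. Since $(4nN+2)^{1/N}\to1$, we obtain
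$$\|A\boxtimes C\|=\|A\|\,\|C\|.$$

The operations in (1.5) commute with external powers, so (1.5) i) and ii) hold for $\|\cdot\|$. By duality we obtain v) for $d=1$.

The product $A\otimes B$ is the restriction of $A\boxtimes B$ to the diagonal, and $\mathcal Hom(A,B)=\mathbb D(A\otimes\mathbb DB)$. This proves iv).

The Fourier transform is composed of a linear inverse image, a quadratic twist, a linear direct image and a shift. Hence $\|\mathrm{FT}A\|\le\|A\|$, and Fourier inversion gives equality. This proves iii).

Finally, $\boxtimes$ is exact for the perverse t-structure [BBD, 4.2.8], so the Künneth formula holds for perverse cohomology. By (1.4),
$$\beta(A^{\boxtimes N})=\sum_{S_1,\dots,S_N}\beta(S_1\boxtimes\dots\boxtimes S_N),$$
where each $S_i$ runs over the constituents of $A$. By i) and iv), each summand lies between $(4nN+2)^{-1}\prod\|S_i\|$ and $\prod\|S_i\|$. Taking $N$-th roots proves ii). $\square$

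## 3. Euler characteristic computations and end of the proof.

**(3.1) Lemma.** *Let $X_j\subseteq\mathbf A^n$ be the zero set of $j$ general polynomials of degree at most $d$. Then*
$$\chi(X_j)=\sum_{i=j}^n\binom ni d^i(1-d)^{n-i}.$$
*In particular, $|\chi(X_j)|\le(2d-1)^n$ and $\chi(X_1)=1-(1-d)^n$.*

*Proof.* The projective closure of $X_j$ and its section at infinity are smooth complete intersections. Their Chern classes show that $\chi(X_j)$ is the coefficient of $h^n$ in
$$(1+h)^n(dh)^j(1+dh)^{-j}.$$
So $\chi(X_j)-\chi(X_{j+1})$ is the coefficient of $h^n$ in $(1+h)^n(dh)^j(1+dh)^{-j-1}$.

Expand $(1+h)^n=\big((1+dh)+(1-d)h\big)^n$. Only the term containing $(1+dh)^j$ contributes, and it gives $\binom njd^j(1-d)^{n-j}$. Since $X_{n+1}$ is empty, the formula follows. $\square$

**(3.2)** *Proof of (0.4) v).* Let $v:\mathbf A^n\to\mathbf A^L$ be the closed embedding given by the non-constant monomials of degree at most $d$. Here $L=\binom{n+d}d-1$.

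The general affine-linear sections of $v(\mathbf A^n)$ are the varieties $X_j$. By (4) and (3.1),
$$\beta(v_!\mathbf 1)\le(4L+2)(2d-1)^n.$$

Let $\Gamma\subset\mathbf A^n\times\mathbf A^m$ be the graph of $\varphi$. The map $(\mathrm{id},\varphi)$ is $v$ followed by an affine-linear map. So the same bound holds for $\beta(\mathbf 1_\Gamma)$.

Apply this to the product of $N$ copies of $\varphi$:
$$\beta(\mathbf 1_\Gamma^{\boxtimes N})\le4\binom{nN+d}{d}(2d-1)^{nN}.$$
The binomial coefficient is a polynomial in $N$. Hence $\|\mathbf 1_\Gamma\|\le(2d-1)^n$.

Now
$$\varphi_!A=\mathrm{pr}_{2!}(\mathbf 1_\Gamma\otimes\mathrm{pr}_1^*A),\qquad\varphi^*C=\mathrm{pr}_{1!}(\mathbf 1_\Gamma\otimes\mathrm{pr}_2^*C).$$
The results of (2.3) give the bounds for these two complexes, and duality gives the other two. Theorem (0.4) is proved. $\square$

**(3.3)** *Proof of (0.5) i).* Put $m=n+1$, and let $Y$ be the affine space of polynomials of degree at most $d$ on $\mathbf A^m$. Let $Z\subset\mathbf A^m\times Y$ be the universal zero set. It is smooth of dimension $\dim Y+m-1$ and affine over $Y$.

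Take $g_0=x_m-f$. By (1.4), there is a quadratic sheaf $\mathcal Q$ with
$$\dim H^{m-1}_c(Z_{g_0},\mathcal Q)=\beta(\mathbf 1_{Z_{g_0}}).$$
By (1.2) applied to $Z\to Y$, we have $\beta(\mathbf 1_{Z_{g_0}})\le\beta(\mathbf 1_{Z_g})$ for general $g$.

The general affine-linear sections of $Z_g$ are general hypersurfaces of degree $d$. By (4) and (3.1),
$$\beta(\mathbf 1_{Z_g})\le(4m+2)\big((d-1)^m+1\big).$$

The sheaf $\mathcal F(f)$ is the direct image of $\mathbf 1_{Z_{g_0}}\otimes\mathcal F(x_m)$ under the projection to $\mathbf A^n$. So it satisfies the same bound. Applying this to $f(x^{(1)})+\dots+f(x^{(N)})$ gives
$$\beta(\mathcal F(f)^{\boxtimes N})\le(4nN+6)\big((d-1)^{nN+1}+1\big).$$
Taking $N$-th roots gives $\|\mathcal F(f)\|\le(d-1)^n$. $\square$

**(3.4)** *Proof of (0.5) ii).* Apply (1.3), with $\mathcal A_a=\mathcal F(ax^d)$ and $\xi=0$, to each coordinate in turn. For a Zariski dense set of $(a_1,\dots,a_n)$, replacing $f$ by $f+\sum a_ix_i^d$ does not decrease $\sum(d-1)^ih^i_c$.

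Since $p\nmid d$, the form $f_d+\sum a_ix_i^d$ is non-singular for general $a$. By Deligne's theorem the weighted sum is then $(d-1)^{2n}$. Dividing by $(d-1)^n$ gives the first inequality.

By Bertini's theorem, $f_d$ is non-singular on a general linear subspace of codimension $\delta$. Deligne's theorem applies to all translates of this subspace. The Leray spectral sequence then gives $h^i_c(\mathcal F(f))=0$ for $i>n+\delta$. Artin's theorem gives vanishing for $i<n$. Hence
$$|S(\Psi,f)|\le\max_{0\le j\le\delta}(d-1)^{n-j}q^{(n+j)/2}.$$
If $\sqrt q\ge d-1$, the maximum is attained at $j=\delta$. Otherwise the asserted estimate follows from the trivial bound $q^n$. $\square$

**(3.5)** *Proof of (0.5) iii).* With $v$ as in (3.2), we can write $X=v^{-1}(\Lambda)$ and $f=g\circ v$, where $\Lambda$ is an affine subspace (possibly empty) and $\deg g\le2$. Thus
$$\mathbf 1_X\otimes\mathcal F(f)=v^*(\mathbf 1_\Lambda\otimes\mathcal F(g)).$$
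Since $\|\mathbf 1_\Lambda\otimes\mathcal F(g)\|\le1$, parts v) and i) of (0.4) give the result. $\square$

**(3.6)** *Remark.* The $n+1$ numbers $|\chi(X_j)-\chi(X_{j+1})|$ add up to $(2d-1)^n$. So some $X_j$ has
$$b(\mathbf 1_{X_j})\ge\frac{(2d-1)^n}{2n+2}.$$
This sheaf is the inverse image of a skyscraper sheaf of norm $1$ under a map of degree $d$. The base $2d-1$ is therefore optimal in both (0.4) v) and (0.5) iii).

**(3.7)** *Proof of (0.5) iv).* We may assume $n\ge1$. Let $P_i={}^pH^i(A)$. Take a general $r$-plane $\Lambda$ and two general hyperplanes $H,H'$ of $\Lambda$. Consider the relative cohomology
$$\Phi(A)=R\Gamma(\Lambda-H,\ H'-H;\ A).$$

For general $H$ one has $R\Gamma_H(\Lambda,A)\simeq R\Gamma(H,A)[-2]$, and likewise for $H\cap H'$ in $H'$. The long exact sequences then show two things:

- $\Phi(A)$ has total dimension at most $4c(A)$;
- $\Phi(P_i)$ has Euler characteristic $a_{n-r}(P_i)$.

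By Beilinson's lemma [Be1, 3.3], each $\Phi(P_i)$ lies in the single degree $r-n$. Hence $\sum_i|a_{n-r}(P_i)|$ is the total dimension of $\Phi(A)$. Summing over $r$,
$$\sum_{i,j}|a_j(P_i)|\le4(n+1)c(A).$$

Let $\iota:\mathbf A^n\to\mathbf P^n$ be the complement of a general hyperplane. Then
$$a_j(\iota_!\iota^*P_i)=a_j(P_i)-a_{j+1}(P_i),$$
so $\sigma(\iota^*P_i)\le3\sum_j|a_j(P_i)|$. By (2.2), for every $C$,
$$\beta(\iota^*A\boxtimes C)\le12(n+1)\,c(A)\,\beta(C).$$

The same argument for $B$ gives $\beta(\iota^*B)\le12(n+1)c(B)$. Take $C=\iota^*B$ and restrict to the diagonal:
$$\beta(\iota^*(A\otimes B))\le144(n+1)^2c(A)c(B).$$

A general flag divides a general $r$-plane into $r+1$ affine spaces. Each is an affine subspace of the complement of a general hyperplane. By (1.5), each contributes at most $144(n+1)^2c(A)c(B)$ to the sum of the Betti numbers of $A\otimes B$ on that plane. Since $r\le n$, this finishes the proof of (0.5). $\square$

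## References

[Be1] A. Beilinson. On the derived category of perverse sheaves. In *Lecture Notes in Math.* 1289, 27–41, 1987.

[Be2] A. Beilinson. Constructible sheaves are holonomic. *Selecta Math.* 22:1797–1819, 2016.

[BBD] A. Beilinson, J. Bernstein and P. Deligne. *Faisceaux pervers*. Astérisque 100, 1982.

[Br] J. Bernstein. The analytic continuation of generalized functions with respect to a parameter. *Funct. Anal. Appl.* 6:273–285, 1972.

[Bo] E. Bombieri. On exponential sums in finite fields II. *Invent. Math.* 47:29–39, 1978.

[De1] P. Deligne. La conjecture de Weil I. *Publ. Math. IHES* 43:273–307, 1974.

[De2] P. Deligne. La conjecture de Weil II. *Publ. Math. IHES* 52:137–252, 1980.

[GL] R. García López. On exponential sums. arXiv preprint, 1997.

[GeL] A. Genestier and S. Lysenko. Geometric Weil representation in characteristic two. *J. Inst. Math. Jussieu* 11:221–271, 2012.

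[HT] H. Hu and J.-B. Teyssier. Estimates for Betti numbers and relative Hermite–Minkowski theorem for perverse sheaves. arXiv:2502.11060.

[K1] N. Katz. Estimates for "singular" exponential sums. *Internat. Math. Res. Notices* 16:875–899, 1999.

[K2] N. Katz. Sums of Betti numbers in arbitrary characteristic. *Finite Fields Appl.* 7:29–44, 2001.

[L1] G. Laumon. Comparaison de caractéristiques d'Euler–Poincaré en cohomologie $l$-adique. *C. R. Acad. Sci. Paris* 292:209–212, 1981.

[L2] G. Laumon. Transformation de Fourier, constantes d'équations fonctionnelles et conjecture de Weil. *Publ. Math. IHES* 65:131–210, 1987.

[Mi] J. Milnor. On the Betti numbers of real varieties. *Proc. Amer. Math. Soc.* 15:275–280, 1964.

[Sa] T. Saito. The characteristic cycle and the singular support of a constructible sheaf. *Invent. Math.* 207:597–695, 2017.

[QST] W. Sawin, A. Forey, J. Fresán and E. Kowalski. Quantitative sheaf theory. *J. Amer. Math. Soc.* 36:653–726, 2023; arXiv:2101.00635.

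[SS] W. Sawin and M. Shusterman. Möbius cancellation on polynomial sequences and the quadratic Bateman–Horn conjecture over function fields. arXiv:2008.09905.

[WZ] D. Wan and D. Zhang. Betti number bounds for varieties and exponential sums. arXiv:2501.12623.
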